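\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\strata}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ra}{\longrightarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
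\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Sections of the Jacobian over Orbit Closures]{Sections of the Jacobian over Orbit Closures: \\ Mordell--Weil Rank, Franchetta for Strata, and Twisted Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every $\GL^+(2,\R)$ orbit closure of translation surfaces, and over all of its finite covers, we compute the Mordell--Weil rank of the factor of the Jacobian that carries the one-form. The rank is the rel times the degree of the field of definition, and up to finite index all sections come from the zeros and marked points. This extends M\"oller's finiteness theorem from Teichm\"uller curves to arbitrary orbit closures, and it solves the strong Franchetta problem for every component of every stratum of Abelian differentials. We also compute the first cohomology of these covers with coefficients in the absolute tangent bundle, except when the monodromy is Fuchsian, in which case its dimension is unbounded.
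\end{abstract}

\maketitle

\section{Introduction}

This paper determines the divisor classes that can be chosen algebraically on the surfaces of a stratum, and solves the corresponding algebraic and topological problems over an arbitrary orbit closure.

\medskip
\noindent\textbf{Background.} A point of a stratum is a closed Riemann surface $X$ of genus $g\geq 1$, a nonzero holomorphic one-form $\omega$, and a nonempty set $\Sigma=\{z_1,\dots,z_n\}$ consisting of the zeros of $\omega$ and possibly some marked points. The points of $\Sigma$ are labelled unless we say otherwise. By Eskin--Mirzakhani--Mohammadi \cite{EM,EMM} and Filip \cite{Fi2}, a $\GL^+(2,\R)$ orbit closure $\M$ is an algebraic variety cut out in period coordinates by real linear equations. Its tangent space $T\subseteq H^1(X,\Sigma;\R)$ lies in an exact sequence of local systems
\[ 0\ra R\ra T\overset{p}{\ra} V\ra 0, \]
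where $p$ is the projection to $H^1(X;\R)$. The \emph{rank} of $\M$ is $r=\frac12\dim V$ and its \emph{rel} is $\rel(\M)=\dim R$. Let $k$ be the smallest field over which the linear equations are defined.

The Galois conjugates of $V$ span the cohomology of a quotient $A$ of the relative Jacobian, and $A$ has real multiplication by $k$. For a component of a stratum, $k=\Q$, the rank is $g$, the rel is $n-1$, and $A$ is the whole Jacobian.

A \emph{finite cover} $\N$ of $\M$ will mean a connected finite unramified cover, in the orbifold sense, of the normalization of $\M$. The \emph{Mordell--Weil group} $A(\N)$ is the group of rational sections of $A$ over $\N$.

\medskip
\noindent\textbf{The Franchetta Problem for Strata.} Franchetta conjectured that the canonical class generates the Picard group of the generic curve of genus $g\geq3$. Arbarello and Cornalba \cite{AC} derived this from work of Harer. Mestrano \cite{Me} and Kouvidakis \cite{Kou} proved the strong form, which concerns all rational sections of the relative Picard scheme. Hain \cite{Hain} treated covers of $\M_g$ defined by finite index subgroups of $\Sp(2g,\Z)$, and Schr\"oer \cite{Sch} treated pointed curves in every characteristic. These theorems do not apply to a stratum, whose image in $\M_{g,n}$ has codimension $g-1$.

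\begin{thm}\label{T:Franchetta}
Let $\strata$ be any component of any stratum of Abelian differentials. Every rational section of the relative Picard scheme over $\strata$ equals $\mathcal O(a_1z_1+\dots+a_nz_n)$ for unique integers $a_i$. In particular, $z_1,\dots,z_n$ freely generate the Picard group of the generic curve of $\strata$.
\end{thm}

\noindent\textbf{Twisted Cohomology of Strata.} The topological counterpart of a section of the Jacobian is a crossed homomorphism to $H_1(X)$. Morita \cite{Mor} classified these for mapping class groups. Hain \cite{Hain} did so rationally, in genus at least three, for finite index subgroups containing the Torelli group. For strata we obtain the answer for all finite index subgroups.

\begin{thm}\label{T:groups}
Let $g\geq2$, and let $\Gamma$ have finite index in the orbifold fundamental group of a component of a stratum in which $\Sigma$ is unlabelled. If $\Gamma$ has $j$ orbits on $\Sigma$, then $H^1(\Gamma,H_1(X;\Q))$ has dimension $j-1$. Moreover, $H^1(\Gamma,H_1(X;\Q))=0$ for every finite index subgroup $\Gamma$ of the hyperelliptic mapping class group.
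\end{thm}

\noindent\textbf{Arbitrary Orbit Closures.} Shioda \cite{Sh} proved that elliptic modular surfaces have finite Mordell--Weil group. M\"oller \cite[Theorem 3.1]{Mo1} proved that $A(\N)$ is finite whenever $\M$ is a closed orbit. For general $\M$, Filip \cite{Fi2} showed that a $k$-linear combination of the differences $z_i-z_j$ is torsion in $A$ if it annihilates $R$. This bounds the rank of the sections that come from $\Sigma$, but leaves open whether there are others. Our main result is that there are none.

\begin{thm}\label{T:MW}
Let $\N$ be a finite cover of an orbit closure $\M$. The $k$-vector space $A(\N)\otimes\Q$ is spanned by the differences $z_i-z_j$ and has dimension $\rel(\M)$. Thus $A(\N)$ is finitely generated of rank $[k:\Q]\cdot\rel(\M)$, and it is finite if and only if $\rel(\M)=0$.
\end{thm}

\begin{rem}
Consider a stratum of quadratic differentials that are not squares, with at most simple poles and with $e$ zeros of even order. For the locus of holonomy double covers, $A$ is the Prym variety up to isogeny and the rel is $e$. So the universal Prym variety has Mordell--Weil rank $e$ over every finite cover of this locus. For a genus two eigenform locus of nonsquare discriminant in $\strata(1,1)$, the Jacobian has Mordell--Weil rank two.
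\end{rem}

Identify $V$ with its dual by the intersection form $\ip{\cdot}{\cdot}$. The local system $R$ is trivial because $\Sigma$ is labelled, so the dual sequence $0\to V\to T^*\to R^*\to0$ has a connecting homomorphism
\[ \Delta:R^*\ra H^1(\N,V). \]
Call $\M$ \emph{Fuchsian} if it has rank one and the monodromy group of $V$ is discrete in $\SL(2,\R)$. Closed orbits and loci of branched covers of them are Fuchsian.

\begin{thm}\label{T:H1}
If $\M$ is not Fuchsian, and in particular if it has rank at least two, then $\Delta$ is an isomorphism for every finite cover $\N$. If $\M$ is Fuchsian, then $\dim H^1(\N,V)$ is unbounded as $\N$ varies.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:groups} given Theorem~\ref{T:H1}]
Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\Sigma$. The rank is $g\geq2$, so $H^1(\Gamma',V)\cong R^*$, which is the space of real divisors of degree zero supported on $\Sigma$. Taking $\Gamma/\Gamma'$-invariants gives the first claim.

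The fundamental group of $\strata^{hyp}(2g-2)$ maps onto the stabilizer of a Weierstrass point, which has finite index in the hyperelliptic mapping class group. Inflation, and restriction to a subgroup of finite index, are injective on $H^1$ with coefficients in a rational vector space. So the second claim follows from the first with $j=1$.
\end{proof}

For sections of the universal curve, Apisa \cite{Ap} used the Kobayashi metric to show that holomorphicity forces $\GL^+(2,\R)$-equivariance, and then located the sections by twisting cylinders. We prove an equivariance statement of this kind for sections of the Jacobian. The Kobayashi metric vanishes on Abelian varieties, so the argument is instead an integration by parts along Teichm\"uller disks. Averaging over these disks is a technique of Kontsevich \cite{Kon}, Forni \cite{Fo} and Filip \cite{Fi1}.

\medskip
\noindent\textbf{Organization.} Section~\ref{S:background} states the results that we quote. Section~\ref{S:Franchetta} derives Theorem~\ref{T:Franchetta} from Theorem~\ref{T:MW}. Sections~\ref{S:energy} and~\ref{S:lemmas} supply an integrability estimate and two algebraic lemmas. In Section~\ref{S:main}, Theorems~\ref{T:MW} and~\ref{T:H1} are reduced to one statement about classes of type $(1,1)$ and one about holomorphic classes. These are proved in Sections~\ref{S:11} and~\ref{S:20}.

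\section{Background}\label{S:background}

The following facts are due to Avila--Eskin--M\"oller \cite{AEM}, Wright \cite{Wr} and Filip \cite{Fi1,Fi3}. They remain valid with marked points, as one sees by taking covers branched over those points.

\begin{thm}\label{T:structure}
The field $k$ is a totally real number field, and $R$, $T$, $V$ have $k$-structures $R_k$, $T_k$, $V_k$. The intersection form is nondegenerate on $V$. The $[k:\Q]$ Galois conjugates of $V$ are subvariations of Hodge structure of $H^1(X;\R)$, and their sum is direct. The monodromy group of $V$ is Zariski dense in $\Sp(V)$.
\end{thm}

Thus $H_1(X;\Q)\to V_k^*\cong V_k$ is onto, and $A$ is the quotient of the Jacobian with $H_1(A;\Q)=V_k$. Let $F\subset V_\C$ be the Lagrangian subbundle of holomorphic one-forms, with Hodge norm $\|a\|^2=|\ip{a}{\bar a}|$, and let $\nabla$ be the Gauss--Manin connection. All of $V_\C$, $F$, $\nabla$ and the section $\omega$ are algebraic, and $\nabla$ has regular singularities. We write $\zeta\in T_\C$ for the period coordinate, so that
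\begin{equation}\label{E:period}
\omega=p\zeta \qquad\text{and}\qquad \nabla_v\,\omega=pv\quad\text{for } v\in T_\C .
\end{equation}

A rational section of an Abelian scheme over a smooth base is regular. Pulling back to a further finite cover is injective on $A(\N)\otimes\Q$ and on $H^1(\N,V)$. It is therefore enough to treat covers that carry a level three structure.

With this level structure the normalization of $\M$ is a principal $\C^*$-bundle over a smooth quasiprojective variety $P$. Given a cover $\N$ of it, let $B\to P$ be the finite cover defined by the image of $\pi_1(\N)$. Then $\N\to B$ is a bundle with fiber $\C^*$. Algebraic maps from $\C^*$ to an Abelian variety are constant, and $H^0(B,V)=0$. Using the Leray spectral sequence for the second equality, we get
\[ A(\N)=A(B)\qquad\text{and}\qquad H^1(\N,V)=H^1(B,V). \]
Both groups depend only on $B$. So, outside of Section~\ref{S:Franchetta}, we may assume the following.

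\begin{ass}\label{A:B}
$B$ is a connected finite unramified cover of $P$, and $\N\to B$ is the pullback of the $\C^*$-bundle over $P$. We fix a smooth projective compactification $\ol B$ with normal crossing boundary, chosen so that the map $B\to\M_{g,n}$ extends to $\ol B\to\ol\M_{g,n}$.
\end{ass}

The group $\SL(2,\R)$ then acts on the unit area locus $\N_1\subset \N$. It preserves a probability measure $\mu$ in the Lebesgue class \cite{EMM}.

\begin{lemma}\label{L:injective}
The map $\Delta$ is injective.
\end{lemma}
\begin{proof}
We must show that a flat section $\ell$ of $T^*$ is zero. The time $t$ geodesic flow multiplies the continuous function $\ell(\operatorname{Re}\zeta)$ by $e^t$. By Poincar\'e recurrence this function vanishes identically, so $\ell=0$.
\end{proof}

The exponential sequence of $A$ gives a $k$-linear map $\delta:A(B)\otimes\Q\to H^1(B,V_k)$, which records the monodromy of a logarithm of a section.

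\begin{lemma}\label{L:delta}
The group $A(B)$ is finitely generated and $\delta$ is injective. The $k$-span of the classes $\delta(z_i-z_j)$ is $\Delta(R_k^*)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:structure}, $A$ has no constant part, so $A(B)$ is finitely generated by the Lang--N\'eron theorem. If $\delta(\sigma)=0$, then a nonzero multiple $\sigma'$ of $\sigma$ has a single-valued logarithm. For every $m$ there is then a holomorphic section whose $m$th multiple is $\sigma'$. This section is algebraic, since it is a component of the finite \'etale cover $[m]^{-1}\sigma'$ of $B$. Hence $\sigma'$ is infinitely divisible, and so it is zero.

Integration along a path from $z_j$ to $z_i$ is a logarithm of $z_i-z_j$. The same path defines an element of $T_k^*$, with some restriction $\ell_{ij}\in R_k^*$. Both $\delta(z_i-z_j)$ and $\Delta(\ell_{ij})$ record the change in this path under monodromy, so they agree up to sign. The functionals $\ell_{ij}$ span $R_k^*$.
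\end{proof}

By Saito \cite{Sa1} (see also \cite{Ar}), $H^1(B,V)$ has a real mixed Hodge structure with weights at least two.

\begin{defn}
A \emph{Hodge class} is a real class of type $(1,1)$ in $W_2H^1(B,V)$.
\end{defn}

\begin{thm}[\cite{Zu,CKS,KK,Sa1,Sa2}]\label{T:Hodge}\leavevmode
\begin{enumerate}
\item Each class in $F^2H^1(B,V_\C)$ is represented by a $\nabla$-closed algebraic one-form with values in $F$.
\item Each Hodge class is represented by a smooth $\nabla$-closed one-form $\theta$ with values in $V$ such that $\theta^{0,1}$ takes values in $F$, and such that $\theta$ is square integrable for the Hodge norm and a K\"ahler metric of Poincar\'e type on $B$.
\item If $\sigma\in A(B)$, then the image of $\delta(\sigma)$ in $H^1(B,V)$ is a Hodge class.
\end{enumerate}
\end{thm}

Statement (1) holds because the logarithmic de Rham complex computes the Hodge filtration. Statement (3) is the Hodge property of the class of a normal function. In (2), $W_2$ is the image of $IH^1(\ol B,V)$, which by \cite{CKS,KK} is the space of $L^2$ harmonic forms, and $\theta$ is the harmonic representative. The decomposition of harmonic forms by type agrees with Saito's. Indeed, restriction to a general complete intersection curve is injective on $H^1$ and respects both, and on a curve they agree by Zucker \cite{Zu}.

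A point of $\N$ is \emph{Hodge generic} if the Mumford--Tate group of $H^1(X;\Q)$ at that point is the generic one. The remaining points lie in countably many proper closed subvarieties.

\begin{thm}[Deligne, Andr\'e \cite{An}]\label{T:Andre}
For a polarized integral variation of Hodge structure on a smooth connected variety, the identity component of the Zariski closure of the monodromy group is a normal subgroup of the generic Mumford--Tate group.
\end{thm}

\section{Twists in Cylinders - Proof of Theorem~\ref{T:Franchetta}}\label{S:Franchetta}

Theorem~\ref{T:MW} describes sections up to finite index. As in Apisa's treatment of marked points \cite{Ap}, full twists in cylinders remove the ambiguity.

\begin{lemma}\label{L:cylinders}
Every component $\strata$ of a stratum contains a surface with the following property. If $y\in H_1(X,\Sigma;\Q)$ has integer intersection number with the core curve of every cylinder, then $y$ is an integral class.
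\end{lemma}
\begin{proof}
By Zorich \cite{Zo}, $\strata$ contains a surface that consists of a single horizontal cylinder. Marked points may be placed on its boundary. Let $s_1,\dots,s_e$ be the horizontal saddle connections and let $s_0$ be a saddle connection crossing the cylinder. Their complement is a disk, so they form a basis of $H_1(X,\Sigma;\Z)$.

The horizontal core curve $\gamma_0$ meets $s_0$ once and misses the other $s_i$. For $j\geq1$, the saddle connection $s_j$ occurs once on the top and once on the bottom of the cylinder. The parallelogram joining these two copies is a cylinder. Its core curve $\gamma_j$ meets $s_j$ once and misses the other horizontal saddle connections. The matrix $(s_i\cdot\gamma_j)$ is therefore triangular with diagonal entries $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Franchetta} given Theorem~\ref{T:MW}]
By Theorem~\ref{T:MW}, the $n-1$ sections $z_i-z_1$ form a basis of $A(\strata)\otimes\Q$. Together with the degree, this gives uniqueness.

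Let $\sigma$ be a section. After subtracting a multiple of $z_1$ it has degree zero, so $m\sigma=\sum c_iz_i$ for integers $m\geq1$ and $c_i$. On each surface, $\sigma$ is then given by integration over a class $y\in\frac1mH_1(X,\Sigma;\Z)$ with boundary $\frac1m\sum c_iz_i$. This class is unique modulo $H_1(X;\Z)$. By continuity its coset is locally constant, and hence invariant under monodromy.

A full twist of a cylinder with core curve $\gamma$ is a loop in $\strata$ whose monodromy sends $y$ to $y\pm(y\cdot\gamma)\gamma$. So $(y\cdot\gamma)\gamma\in H_1(X;\Z)$. The curve $\gamma$ is simple and has nonzero period, so its homology class is primitive, and $y\cdot\gamma\in\Z$. Lemma~\ref{L:cylinders} shows that $y$ is integral. Thus $\sigma$ is the class of the boundary of $y$, which is an integral divisor supported on $\Sigma$.
\end{proof}

\section{Positive Forms along Teichm\"uller Disks}\label{S:energy}

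For $x=(X,\omega)\in\N_1$, let $\iota_x:\HH\to B$ be the Teichm\"uller disk
\[ \iota_x(\tau)=[\omega_\tau],\qquad \omega_\tau=\operatorname{Re}\omega+\tau\operatorname{Im}\omega . \]
These holomorphic disks foliate $B$. Give $\HH$ the metric of curvature $-1$, with area form $dA$. For fixed $\tau$, the point $\iota_x(\tau)$ is the projection of $g_\tau x$, where $g_\tau\in\SL(2,\R)$ does not depend on $x$. So every bounded or nonnegative Borel function $\psi$ on $B$ satisfies
\begin{equation}\label{E:invariance}
\int\psi(\iota_x(\tau))\,d\mu(x)=\int\psi\,d\mu\qquad\text{for all }\tau\in\HH .
\end{equation}

\begin{defn}
The \emph{density} of a real $(1,1)$-form $\beta$ on $B$ is the function $e_\beta$ on $B$ defined by $\iota_x^*\beta=(e_\beta\circ\iota_x)\,dA$.
\end{defn}

\begin{prop}\label{P:energy}
Let $\beta$ be a smooth closed semipositive $(1,1)$-form on $B$ that has finite mass with respect to a K\"ahler metric on $\ol B$. Then $\int e_\beta\,d\mu<\infty$.
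\end{prop}
\begin{proof}
Embed the coarse space of $\ol\M_{g,n}$ in a projective space, and let $\eta$ be the pullback to $\ol B$ of the Fubini--Study form.

\smallskip
\noindent\textbf{Part 1: The density of $\eta$ is bounded.}

Cotangent vectors to the stack $\ol\M_{g,n}$ are quadratic differentials with at most simple poles at the marked points. Near a node $uv=t$, a holomorphic family of cotangent vectors is a holomorphic combination of $du^2/u$ and $dv^2/v$ (compare \cite{Ma}). Its $L^1$ norm is therefore locally bounded. The $L^1$ norm is dual to the Teichm\"uller metric, so by compactness any smooth Hermitian metric on $\ol\M_{g,n}$ is at most a constant times the Teichm\"uller metric. Up to a fixed scale the maps $\iota_x$ are local isometries for the Teichm\"uller metric. Hence $e_\eta$ is bounded.

\smallskip
\noindent\textbf{Part 2: Comparison of $\beta$ with $\eta$.}

By the Skoda--El Mir theorem \cite[Chapter III, \S2]{De}, the extension of $\beta$ by zero is a closed positive current on $\ol B$. The pointed curve determines $\omega$ up to scale, so $\ol B\to\ol\M_{g,n}$ is generically finite onto its image and $[\eta]$ is big. By Kodaira's lemma, for some large $C$ the class $C[\eta]-[\beta]$ is the sum of the class of a K\"ahler form $\kappa$ and the class of an effective divisor $E$. So there is a quasi-plurisubharmonic function $\varphi$ on $\ol B$ with
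\[ dd^c\varphi=\beta+\kappa+[E]-C\eta . \]
It is bounded above and smooth on $B-E$, and it tends to $-\infty$ along $B\cap E$.

Let $\chi_j:\R\to\R$ be smooth and convex, constant on $(-\infty,-j-1]$, and of slope one on $[-j,\infty)$. Then $\varphi_j=\chi_j(\varphi)$ is smooth and bounded on $B$, and
\[ dd^c\varphi_j\geq\chi_j'(\varphi)\,\beta-C\eta . \]

\noindent\textbf{Part 3: Averaging.}

Let $D\subset\HH$ be the disk of radius one about $i$, and let $\mathcal G>0$ be its suitably normalized Green's function with pole at $i$. By Green's formula, the mean of $\varphi_j\circ\iota_x$ over $\partial D$ minus its value at $i$ is at least
\[ \int_D\mathcal G\cdot\big(\chi_j'(\varphi)e_\beta-Ce_\eta\big)\circ\iota_x\;dA . \]
By \eqref{E:invariance}, the difference of the mean and the central value integrates to zero in $x$. Using \eqref{E:invariance} again, together with Tonelli's theorem, we find
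\[ \int\chi_j'(\varphi)\,e_\beta\,d\mu\leq C\int e_\eta\,d\mu . \]
The divisor $E$ has measure zero, so the proposition follows from Fatou's lemma as $j\to\infty$.
\end{proof}

\section{Finite Monodromy and Systems of Quadrics}\label{S:lemmas}

The two lemmas in this section are needed only for Theorem~\ref{T:H1}. The first is a case of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, combined with Theorem~\ref{T:Andre}. We include a proof, which uses their method.

Let $\N^\circ\subseteq\N$ be Zariski open and let $x\in\N^\circ$ be Hodge generic. Put $G=\Sp(V_{\C,x})$, with Lie algebra $\mathfrak g$. Let $\Fr$ be the variety of pairs $(y,u)$, where $y\in\N^\circ$ and $u:V_{\C,x}\to V_{\C,y}$ is a symplectic isomorphism. Over a ball $U$ around $x$, parallel transport identifies $\Fr$ with $U\times G$. Let $m:U\times G\to G$ be the projection.

\begin{lemma}\label{L:AS}
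Let $\Lambda\subseteq U$ be a connected complex submanifold through $x$. Suppose that $\Lambda\times\{1\}$ lies in a Zariski closed set $Z\subseteq\Fr$ for which $m(Z\cap(U\times G))$ has empty interior. Then a dense open subset of $\Lambda\times\{1\}$ lies in a smooth connected locally closed subvariety $Y\subseteq\Fr$ over which $V$ has finite monodromy. The Hodge filtrations of $V$ and of its Galois conjugates are flat along $Y$ and along $\Lambda$.
\end{lemma}
\begin{proof}
The $\mathfrak g$-valued form $\Omega=u^{-1}\nabla u$ on $\Fr$ is algebraic, and it equals $m^{-1}dm$ on $U\times G$. Let $\ol Y\subseteq Z$ be the Zariski closure of $\Lambda\times\{1\}$. It is irreducible, and every nonempty open piece of $\Lambda\times\{1\}$ is Zariski dense in it. Let $Y$ be the set of smooth points of $\ol Y$ at which the restriction of $\Omega$ has maximal rank.

Choose $y_0\in Y\cap(\Lambda\times\{1\})$. By the constant rank theorem, $m$ maps a neighborhood of $y_0$ in $Y$ submersively onto a submanifold of $G$. Let $\mathfrak h$ be the tangent space of this submanifold at $1$. By hypothesis $\mathfrak h\neq\mathfrak g$. We have $\Omega(T_yY)=\mathfrak h$ for all $y\in\Lambda\times\{1\}$ near $y_0$. Since $y\mapsto\Omega(T_yY)$ is algebraic, the same equality holds on all of $Y$. The equation $d\Omega(v,w)=-[\Omega(v),\Omega(w)]$ now shows that $\mathfrak h$ is a subalgebra.

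The continuation of $m$ along any path in $Y$ starting at $y_0$ stays in the connected Lie subgroup with Lie algebra $\mathfrak h$. So this subgroup contains the monodromy of $V$ over $Y$. If $\mathfrak h=0$ the subgroup is trivial. Otherwise it lies in the normalizer of $\mathfrak h$, which is a proper algebraic subgroup because $\mathfrak g$ is simple. In both cases the monodromy over $Y$ is not Zariski dense in $G$.

Since $\ol Y$ is irreducible and contains $(x,1)$, a very general point of $Y$ lies over a Hodge generic point. So $H^1(X;\Q)$ has the same generic Mumford--Tate group over $Y$ as over $\N$. By Theorem~\ref{T:Andre}, the connected algebraic monodromy group over $Y$ is normalized by the one over $\N$. Its image in $G$ is thus a proper connected normal subgroup, and so is trivial.

Hence $V$ has finite monodromy over $Y$, and so do its Galois conjugates. Their period maps are bounded holomorphic maps on a finite cover of $Y$, so they are constant. By continuity they are also constant on $\Lambda$.
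\end{proof}

The second lemma is a homogeneous version of Rudin's theorem \cite{Ru} that proper holomorphic maps from a ball are quotients by reflection groups.

\begin{lemma}\label{L:quadrics}
Let $F_0$ be a Hermitian vector space of dimension $r$, and let $\cQ\subseteq\Sym^2F_0^*$ be a subspace of dimension $r$. Define $\phi:F_0\to\cQ^*$ by $\phi(a)(Q)=Q(a,a)$. Suppose that $\phi(a)=\phi(a')$ implies $\|a\|=\|a'\|$. Then $\cQ$ is the space of diagonal forms in some orthonormal basis.
\end{lemma}
\begin{proof}
We have $\phi^{-1}(0)=\{0\}$, so $\phi$ is finite and surjective. If $a_0$ and $a_1$ lie in a general fiber, there is a local biholomorphism $\sigma$ with $\sigma(a_0)=a_1$ and $\phi\circ\sigma=\phi$. It satisfies $\|\sigma(a)\|^2=\|a\|^2$. Polarizing this identity shows that $\sigma$ preserves the Hermitian product of any two points near $a_0$. So $\sigma$ is the restriction of a unitary map.

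The group $\Gamma$ of unitary maps preserving $\phi$ has finite orbits, so it is finite. We have just seen that it is transitive on a general fiber. Thus $F_0/\Gamma\to\cQ^*$ is finite and birational, and hence an isomorphism. In other words, the invariants of $\Gamma$ form a polynomial ring generated by $\cQ$. By the Chevalley--Shephard--Todd theorem, $\Gamma$ is generated by reflections.

There is no invariant linear form, so $\Gamma$ is a product of nontrivial irreducible reflection groups acting on orthogonal summands of $F_0$. An invariant quadratic form is a sum of invariant forms on the summands. By Schur's lemma, each summand carries at most one such form up to scale. Since $\dim\cQ=r$, there are $r$ summands and each is a line.
\end{proof}

\section{Proof of Theorems~\ref{T:MW} and~\ref{T:H1}}\label{S:main}

Recall that Assumption~\ref{A:B} is in force. Both theorems follow from the next two statements.

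\begin{thm}\label{T:11}
Every Hodge class lies in $\Delta(R^*)$.
\end{thm}

\begin{thm}\label{T:20}
If $B$ carries a nonzero $\nabla$-closed algebraic one-form with values in $F$, then $\M$ is Fuchsian.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:MW} given Theorem~\ref{T:11}]
By Theorems~\ref{T:Hodge}(3) and~\ref{T:11}, the image of $\delta$ lies in $H^1(B,V_k)\cap\Delta(R^*)$. Since $\Delta$ is defined over $k$, this intersection is $\Delta(R_k^*)$. By Lemma~\ref{L:delta}, $\delta$ is an isomorphism onto $\Delta(R_k^*)$ and the differences $z_i-z_j$ span $A(B)\otimes\Q$ over $k$. By Lemma~\ref{L:injective} the dimension is $\rel(\M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:H1} given Theorems~\ref{T:11} and~\ref{T:20}]
Suppose that $\M$ is not Fuchsian. Then $F^2H^1(B,V_\C)=0$ by Theorems~\ref{T:Hodge}(1) and~\ref{T:20}. By Hodge symmetry, every Hodge type $(a,b)$ that occurs has $a,b\leq1$. The weights are at least two, so $H^1(B,V)$ is pure of type $(1,1)$. Now $\Delta$ is onto by Theorem~\ref{T:11} and injective by Lemma~\ref{L:injective}.

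Suppose that $\M$ is Fuchsian. The monodromy group is then a finitely generated nonelementary discrete subgroup of $\SL(2,\R)$. It has torsionfree finite index subgroups $\Gamma$ of arbitrarily negative Euler characteristic, and $\dim H^1(\Gamma,V)\geq-2\chi(\Gamma)$. Inflation embeds $H^1(\Gamma,V)$ in the cohomology of the corresponding finite cover.
\end{proof}

\section{Proof of Theorem~\ref{T:11}}\label{S:11}

\begin{ass}
The form $\theta$ represents a Hodge class and is as in Theorem~\ref{T:Hodge}(2).
\end{ass}

Both $\omega$ and the values of $\theta^{0,1}$ lie in the Lagrangian $F$. So the scalar one-form $\ip{\theta}{\omega}$ has type $(1,0)$. Define a continuous function on $B$ by
\[ h=\frac{|\ip{\theta(v)}{\omega}|^2}{\operatorname{Area}(\omega)}, \]
where $v$ is any unit vector tangent to the Teichm\"uller disk.

\begin{lemma}\label{L:integrable}
The function $h$ is $\mu$-integrable.
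\end{lemma}
\begin{proof}
The real two-form $(v,w)\mapsto\ip{\theta(v)}{\theta(w)}$ is closed because $\theta$ is. It has type $(1,1)$, since $\theta^{0,1}$ takes values in $F$ and $\theta^{1,0}$ takes values in $\ol F$. For the same reason, a constant multiple $\beta$ of this form satisfies $\beta(v,iv)=\|\theta^{0,1}(v)\|^2$. So $\beta$ is semipositive, and the square integrability of $\theta$ says that $\beta$ has finite mass for a metric of Poincar\'e type. Such a metric dominates a K\"ahler metric on $\ol B$, so Proposition~\ref{P:energy} applies. By the Cauchy--Schwarz inequality, $h$ is at most a constant times $e_\beta$.
\end{proof}

\begin{prop}\label{P:vanish}
The form $\ip{\theta}{\omega}$ vanishes on every $\GL^+(2,\R)$ orbit.
\end{prop}
\begin{proof}
Fix $x=(X,\omega)\in\N_1$ and pull back by $\iota_x$. On $\HH$ we may write $\theta=db$, where $b$ is a smooth map to the real vector space $V_x$. Set $b_1=\ip{b}{\operatorname{Re}\omega}$ and $b_2=\ip{b}{\operatorname{Im}\omega}$. These functions are real, and
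\[ \ip{\theta}{\omega_\tau}=db_1+\tau\,db_2=u\,d\tau \]
for a smooth function $u$. Write $\tau=\tau_1+i\tau_2$. The area of $\omega_\tau$ is $\tau_2$, so $h\circ\iota_x=\tau_2|u|^2$.

Subtracting the complex conjugate of the displayed equation gives
\[ db_2=\frac{u\,d\tau-\bar u\,d\bar\tau}{2i\tau_2}. \]
Differentiating the same equation gives $du\wedge d\tau=d\tau\wedge db_2=\bar u\,\tau_2^{-1}d\tau_1\wedge d\tau_2$. Therefore
\[ d(u^2d\tau)=2\,(h\circ\iota_x)\,dA . \]
On the other hand, the value of $u^2d\tau$ on a unit vector has modulus $h\circ\iota_x$. Stokes' theorem on the disk $D_L$ of radius $L$ about $i$ gives
\[ 2\int_{D_L}h\circ\iota_x\,dA\;\leq\;\int_{\partial D_L}h\circ\iota_x\,ds . \]
Integrate over $x$ and apply \eqref{E:invariance}. The result is
\[ 4\pi(\cosh L-1)\int h\,d\mu\;\leq\;2\pi\sinh L\int h\,d\mu . \]
The integral is finite by Lemma~\ref{L:integrable}, so taking $L$ large shows that it is zero. Since $h$ is continuous and $\mu$ has full support, $h=0$. Finally, $\theta$ is pulled back from $B$, and $\GL^+(2,\R)$ orbits project to Teichm\"uller disks.
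\end{proof}

\begin{rem}
For a Teichm\"uller curve, Proposition~\ref{P:vanish} amounts to M\"oller's vanishing of the $(1,1)$ part in \cite{Mo1}. The next step uses Kontsevich's observation, recorded in \cite{Mo2}, that holomorphicity and $\GL^+(2,\R)$-invariance together force linearity in period coordinates.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{T:11}]
On the universal cover $\wt\N$ write $\theta=db$, with $b:\wt\N\to V$ real, and set $f=\ip{b}{\omega}$. By \eqref{E:period},
\[ df(v)=\ip{\theta(v)}{\omega}+\ip{b}{pv}\qquad\text{for }v\in T_\C . \]
This is complex linear in $v$, so $f$ is holomorphic. The vector $\bar\zeta$ is tangent to the $\GL^+(2,\R)$ orbit of $\zeta$. By Proposition~\ref{P:vanish}, and because $b$ is real,
\[ df_\zeta(\bar\zeta)=\ip{b}{\bar\omega}=\ol{f(\zeta)} . \]

Work in a period chart about $\zeta_0$. The function $df_\zeta(w)-\ol{f(\bar w)}$ is holomorphic in $(\zeta,w)$ near $(\zeta_0,\bar\zeta_0)$. It vanishes where $w=\bar\zeta$, so it vanishes identically. Setting $\zeta=\zeta_0$ shows that $f$ is a linear function $\ell$ of the period coordinate. The identity then reads $\ell(w)=\ol{\ell(\bar w)}$, so $\ell$ is real. By analytic continuation, $f=\ell(\zeta)$ on all of $\wt\N$ for one $\ell\in T^*$.

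The class of $\theta$ is represented by the cocycle $c$ on $\pi_1(\N)$ defined by $b(\gamma y)=\gamma b(y)+c(\gamma)$. Since $\zeta(\gamma y)=\gamma\zeta(y)$, we obtain $\ell(\gamma\zeta)=\ell(\zeta)+\ip{c(\gamma)}{p\gamma\zeta}$. That is,
\[ \ip{c(\gamma)}{p(\cdot)}=\ell-\ell\circ\gamma^{-1}. \]
So the class of $\theta$ maps to zero in $H^1(\N,T^*)$, and hence it lies in $\Delta(R^*)$.
\end{proof}

\section{Proof of Theorem~\ref{T:20}}\label{S:20}

\begin{ass}
The form $\alpha$ is the pullback to $\N$ of a nonzero $\nabla$-closed algebraic one-form on $B$ with values in $F$. Let $\rho\geq1$ be the maximal rank of $\alpha:T_\C\to F$, and let $\N^\circ$ be the Zariski open set where this rank is attained. On $\N^\circ$, let $K$ be the kernel of $\alpha$ and let $W$ be its image.
\end{ass}

Locally $\alpha=ds$ for a holomorphic map $s$ to $V_\C$. On a small ball in $\N^\circ$, the map $s$ is a submersion onto a manifold of dimension $\rho$. Its fibers are tangent to $K$, and $W_y$ is the tangent space to the image at $s(y)$. In particular $W_y$ depends only on $s(y)$.

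\begin{lemma}\label{L:kernel}
If $pv\in F$, then $\alpha(v)=0$.
\end{lemma}
\begin{proof}
Let $f=\ip{s}{\omega}$. Since $\ip{\alpha}{\omega}=0$, we have $df(v)=\ip{s}{pv}$. The Hessian of $f$ in period coordinates is symmetric, so
\[ \ip{\alpha(w)}{pv}=\ip{\alpha(v)}{pw}\qquad\text{for all }v,w\in T_\C . \]
If $pv\in F$, the left side is zero for all $w$. Since $p$ is onto, $\alpha(v)=0$.
\end{proof}

\begin{prop}\label{P:rank}
The rank $r$ of $\M$ is one.
\end{prop}
\begin{proof}
Suppose that $r\geq2$. The derivative of the period map of $V$ in the direction $v$ is the symmetric form $Q_v(a,a')=\ip{\nabla_va}{a'}$ on $F$. By \eqref{E:period},
\begin{equation}\label{E:Q}
Q_v(\omega,a)=\ip{pv}{a}\qquad\text{for }a\in F.
\end{equation}

\noindent\textbf{Part 1: $Q_v=0$ if and only if $pv\in F$.}

If $Q_v=0$, then $pv\in F$ by \eqref{E:Q}, since $F$ is Lagrangian. For the converse, let $x\in\N^\circ$ be Hodge generic, let $\Lambda$ be the local fiber of $s$ through $x$, and let
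\[ Z=\{(y,u)\in\Fr : u(W_x)=W_y\}. \]
This set is Zariski closed and contains $\Lambda\times\{1\}$. The $G$-orbit of $W_x$ is the Grassmannian of isotropic $\rho$-planes. Since $r\geq2$ and $1\leq\rho\leq r$, its dimension satisfies
\[ 2\rho(r-\rho)+\tfrac12\rho(\rho+1)>\rho . \]
The planes $W_y$ with $y$ near $x$ depend on only $\rho$ parameters, so they form a null set in this Grassmannian. Hence Lemma~\ref{L:AS} applies, and $F$ is flat along $\Lambda$. Thus $Q_v=0$ for $v\in K_x$. By Lemma~\ref{L:kernel} this includes every $v$ with $pv\in F$, and we conclude that $K=p^{-1}(F)$. Hodge generic points are dense, so the claim holds everywhere by continuity.

It follows that the period map has constant rank $r$. The spaces $\cQ=\{Q_v: v\in T_\C\}$ form a holomorphic subbundle of $\Sym^2F^*$ of rank $r$. They are the tangent spaces to the local images of the period map. So $\cQ$ is flat along any manifold on which $F$ is flat.

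\smallskip
\noindent\textbf{Part 2: At each point, $\cQ$ is diagonal in an orthonormal basis of $F$.}

Give $\cQ$ the operator norm and $\cQ^*$ the dual norm. The map $\phi:F\to\cQ^*$ of Lemma~\ref{L:quadrics} satisfies $\|\phi(a)\|\leq\|a\|^2$. We first show that equality holds for $a=\omega$.

Consider the holomorphic disk $t\mapsto\zeta+t\bar\zeta$, $|t|<1$, in the $\GL^+(2,\R)$ orbit. The Hodge filtration at $t$ is the graph of a map $S(t):F\to\ol F$ with $\|S(t)\|<1$ and $S(0)=0$. The Schwarz lemma gives $\|Q_{\bar\zeta}\|=\|S'(0)\|\leq1$. By \eqref{E:Q}, $|Q_{\bar\zeta}(\omega,\omega)|=\|\omega\|^2$. So $\|\phi(\omega)\|=\|\omega\|^2$ at every point of $\N$.

Now take $x$ and $\Lambda$ as in Part 1, and let $Y$ be the variety given by Lemma~\ref{L:AS}. On a connected finite cover $Y'$ of $Y$, the local system $V$ is trivial, and $F$ and $\cQ$ are constant and identified with $F_x$ and $\cQ_x$. The flat trivialization is algebraic because $\nabla$ is regular. So $\omega$ defines an algebraic map $Y'\to F_x$. Since $\Lambda$ has tangent space $p^{-1}(F)$, equation \eqref{E:period} shows that the image of this map has interior. The image is constructible, so it is dense in $F_x$.

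Hence $\|\phi(a)\|=\|a\|^2$ for all $a\in F_x$, and Lemma~\ref{L:quadrics} proves the claim at $x$. It follows at all other points by density and the compactness of the set of orthonormal bases.

\smallskip
\noindent\textbf{Part 3: The monodromy is not Zariski dense.}

Let $L_1,\dots,L_r$ be the lines spanned by such a basis. They are the eigenlines of $Q_1^{-1}Q_2$ for a general pair $Q_1,Q_2\in\cQ$. So they are determined by $\cQ$ up to order, and they vary holomorphically. Choose local holomorphic generators $a_i$ of $L_i$, and let $i\neq j$.

We have $\ip{\nabla a_i}{a_j}=0$ because $\cQ$ is diagonal. Differentiating $\ip{a_i}{\bar a_j}=0$ gives
\[ \ip{\nabla a_i}{\bar a_j}+\ip{a_i}{\nabla\bar a_j}=0 . \]
The first term has type $(1,0)$ and the second has type $(0,1)$, so both vanish. Therefore $\nabla a_i$ takes values in $L_i\oplus\ol L_i$, and by conjugation so does $\nabla\bar a_i$. The $r$ planes $L_i\oplus\ol L_i$ are thus flat, and the monodromy permutes them. Since $r\geq2$, this contradicts Theorem~\ref{T:structure}.
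\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:20}]
By Proposition~\ref{P:rank}, $F=\C\omega$. By Lemma~\ref{L:kernel},
\[ \alpha(v)=q\,\ip{pv}{\omega}\,\omega \]
for a nonzero algebraic function $q$ on $\N$. Since $\alpha$ is pulled back from $B$, the function $q$ is homogeneous of degree $-3$, and so it is nonconstant. Since $ds$ vanishes on $\ker p$, both $s$ and $q$ are locally functions of the vector $\omega\in V_\C$ alone.

Let $x\in\N^\circ$ be Hodge generic, let $\Lambda$ be the local level set of $\omega$ through $x$, and let
\[ Z=\{(y,u)\in\Fr: u(\omega_x)=\omega_y\text{ and }q(y)=q(x)\}. \]
This Zariski closed set contains $\Lambda\times\{1\}$. Every element of $m(Z\cap(U\times G))$ sends $\omega_x$ into a fixed analytic curve in $V_{\C,x}\cong\C^2$, so this set has empty interior. By Lemma~\ref{L:AS}, the Hodge filtrations of all Galois conjugates of $V$ are flat along $\Lambda$.

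Let $d=[k:\Q]$, and let $(\tau,\Pi):\wt\N\to\HH\times\HH^{d-1}$ be the period map of $V$ and its other conjugates. We have shown that $d\Pi$ vanishes on $\ker p$ at a dense set of points, and hence everywhere. It also vanishes in the direction of scaling. The map $\tau$ records the line $\C\omega$, so it is a submersion and these directions span $\ker d\tau$. Thus $\Pi$ is locally a function of $\tau$.

A lifted Teichm\"uller disk gives a holomorphic section $j:\HH\to\wt\N$ of $\tau$. Then $\Pi=\Pi\circ j\circ\tau$ near the image of $j$, and so everywhere. The image of the period map is therefore the graph of $\Pi\circ j$. The monodromy group preserves a lattice in the sum of the conjugates of $V$, so it acts properly discontinuously on $\HH^d$, and hence on this graph. The first projection identifies the graph equivariantly with $\HH$. So the monodromy group of $V$ is discrete, and $\M$ is Fuchsian.
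\end{proof}

\end{document}
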